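\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{CC}{Cabling Conjecture}
\newtheorem*{TS}{Two Summands Conjecture}
\newtheorem*{repA}{Theorem \ref{thm:two}}
\newtheorem*{repB}{Theorem \ref{thm:cable}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{A note on great webs and reducible surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Dehn surgery on a knot in the three-sphere has at most two prime summands, except possibly when the slope is $\pm6$, $\pm10$ or $\pm12$. We also show that a reducible surgery satisfies the Cabling Conjecture unless its lens space summands belong to an explicit finite list.
\end{abstract}

\maketitle

\section{Introduction}

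Only one way is known to obtain a reducible manifold by Dehn surgery on a nontrivial knot in $S^3$. If $J_{p,q}$ is the $(p,q)$--cable of a possibly trivial knot $J$, with winding number $p\geq2$, then
$$S^3_{pq}(J_{p,q})\cong L(p,q)\#S^3_{q/p}(J).$$
We call such a surgery \emph{cabled}. Gonz\'alez-Acu\~na and Short proposed that there are no other examples.

\begin{CC}[\cite{GAS}]
Every reducible surgery on a nontrivial knot in $S^3$ is cabled.
\end{CC}

A reducing slope is a nonzero integer \cite{Gabai,GL87}, and the resulting manifold has a lens space summand \cite{GL89}. The conjecture holds for non-hyperbolic knots \cite{Moser,Sch}, for knots with at most five bridges \cite{Grove}, and when all the summands are lens spaces \cite{Greene}. Cabled surgeries have exactly two prime summands, so the following is a special case.

\begin{TS}
No surgery on a knot in $S^3$ has more than two prime summands.
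\end{TS}

By \cite{Howie02,VS}, a counterexample has the form $S^3_r(K)\cong L_1\#L_2\#Y$, where $Y$ is an integer homology sphere and the $L_i$ are lens spaces whose orders are coprime and have product $|r|$. Meier \cite{Meier} proved that $K$ cannot be slice. Bodish and DeYeso \cite{BD} extended this by showing that $K$ has slice genus at least $(p-1)(q-1)/2$, where $p$ and $q$ are the two orders. Zufelt \cite{Zufelt}, improving on Howie \cite{Howie10}, showed that $|r|$ is at most the bridge number of $K$. These bounds all depend on the knot. Our first result does not.

\begin{theorem}\label{thm:two}
Let $K$ be any knot in $S^3$. If $|r|\notin\{6,10,12\}$, then $S^3_r(K)$ has at most two prime summands.
\end{theorem}

The proof uses the great webs of Gordon and Luecke. Zufelt showed that a lens space summand of order $p$ marks $p$ vertices of a web that are equally spaced along $K$. We show that a summand of order $q\geq4$ forces a block of consecutive vertices, a fraction $1-3/q$ of the total, to carry parallel bigons. With three summands the marked vertices must avoid such a block, and so $1/p+3/q>1$. The same blocks bear on the Cabling Conjecture itself.

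\begin{theorem}\label{thm:cable}
Suppose that a reducible surgery on a nontrivial knot in $S^3$ is not cabled. Then each of its lens space summands is, up to orientation, $L(p,1)$ or $L(p,2)$ with $p\leq29$.
\end{theorem}

In particular, the Cabling Conjecture holds for slopes with $|r|\geq30$ whenever $|r|$ is a prime power or $K$ is slice. In both cases the lens space summand of a counterexample would have order $|r|$; for slice knots this is \cite[Theorem 1.3]{BD}.

We do not settle either conjecture completely. The pairs of orders $\{2,3\}$, $\{2,5\}$ and $\{3,4\}$ escape our argument, and for these the slice case still rests on \cite{Meier}.

\section{Minimal spheres and great webs}

For the rest of the paper, $K$ is nontrivial and $M=S^3_r(K)$ is a reducible surgery that is \emph{not cabled}. Let $X$ be the exterior of $K$ and let $K^*\subset M$ be the dual knot. The group $H_1(M)$ is finite cyclic, and $K^*$ normally generates $\pi_1(M)$. For a surface $S\subset M$ transverse to $K^*$, write $|S|$ for the number of points of $S\cap K^*$.

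Let $L$ be a lens space summand of $M$, of order $p$. By \cite{Greene}, $M$ has a prime summand $Y$ that is not a lens space. Call a sphere \emph{admissible} if $L$ is a summand of one side and $Y$ is a summand of the other. Following \cite{Howie10}, choose a \emph{minimal sphere} $P$ for $L$, meaning an admissible sphere with $n=|P|$ least. Denote its sides by $M_L$ and $M_Y$. A reducing sphere that meets $K^*$ twice gives an essential annulus of slope $r$ in $X$, which is a cabling annulus. Hence $n=2m\geq4$.

\begin{lemma}\label{lem:exchange}
Let $D\subset P$ be a disk, and let $D'$ be a properly embedded disk in one side of $P$ with $\partial D'=\partial D$. Then $D\cup D'$ or $(P\setminus D)\cup D'$ is admissible. In particular, if $|D|+|D'|<n$, then $|D|\leq|D'|$.
\end{lemma}

\begin{proof}
The disk $D'$ cuts that side into two pieces bounded by these spheres, and one of the pieces has the relevant prime summand. The last statement follows from minimality.
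\end{proof}

Thus $P\cap X$ is incompressible. In the rest of this section only, we allow $P$ to be a disjoint union of $c$ minimal spheres, with $n=|P|$.

Thin position \cite[Section 4]{Gabai} gives a sphere $Q\subset S^3$, meeting $K$, such that each boundary circle of $Q\cap X$ meets each boundary circle of $P\cap X$ once, and no arc of $P\cap Q$ is boundary-parallel in $P\cap X$. By incompressibility, we may assume that no circle of $P\cap Q$ bounds a disk in $Q\cap X$.

As usual \cite{Gordon}, the arcs are the edges of graphs $G_P\subset P$ and $G_Q\subset Q$, whose vertices are the disks of $P\setminus X$ and $Q\setminus X$. Vertices have signs, and each end of an edge is \emph{labeled} by the corresponding vertex of the other graph. The \emph{character} of an end is the product of the signs of its vertex and its label. The \emph{parity rule} says that the two ends of an edge have opposite characters. The \emph{corners} of a face are the arcs in which it meets vertices.

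A \emph{web} is a disk $F\subset S^3$ that meets $K$ in a nonempty set of vertices of one sign, such that every component of $F\cap P$ is an arc with at least one end on a vertex. As in $Q$, each vertex carries each of the $n$ labels once. Arcs that run to $\partial F$ are \emph{ghosts}, and the others are the \emph{edges} of $F$.

\begin{proposition}[Gordon--Luecke]\label{prop:web}
The sphere $Q$ contains a web that has at most $n-2c$ ghosts and contains every edge of $G_Q$ joining two of its vertices.
\end{proposition}

See \cite{GL89,Gordon} for connected $P$. The disconnected case is stated in \cite{Zufelt}, with the remark that it needs checking. Since we depend on it, we include a condensed form of the argument of \cite{GL89}.

\begin{proof}
For a nonempty set $U$ of vertices of $G_Q$, let $\delta(U)$ be the number of edges with exactly one end in $U$. Call $U$ \emph{uniform} if its elements have one sign. Let $G(U)\subset G_P$ consist of all vertices and the edges having a label in $U$.

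A \emph{type} $\tau$ on $U$ is an orientation of each arc of $K\setminus U$. It has a set $C(\tau)$ of sources and a set $A(\tau)$ of sinks, together called \emph{switches}. The boundary of a vertex of $G_P$ is a longitude of $K$, so $\tau$ orients the corners of $G(U)$. A disk face is \emph{coherent} if its corners all point the same way around it. The type is \emph{free} if $G(U)$ has no coherent disk face.

\emph{Step 1: There is a free type on the set of all vertices.} Parry \cite{Parry} proved the following. Suppose that every vector $a$ in a set $\mathcal A\subset\Z^k$ has $\sum|a_i|\geq2$, and that for every $x\in\mathbb R^k$ some $a\in\mathcal A$ has all $a_ix_i\geq0$. Then the quotient of $\Z^k$ by some subset of $\mathcal A$ has torsion.

Now $G_P$ has no monogons. If every orientation of the arcs of $K$ on one side of $Q$ had a coherent face, then the union of $Q$, those arcs and some faces would have torsion in its first homology. This contradicts Alexander duality. So choose an orientation with no coherent face on each side.

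\emph{Step 2: A criterion.} Let $\tau$ be free on $U$, and let $E$ be a disk face of $G(U')$, where $U'\subset U$. As we travel around $\partial E$, the type points forward or backward. It changes direction either inside a corner (a \emph{corner change}) or between consecutive corners (an \emph{edge change}). Let $\iota(E)$ be the number of corner changes minus the number of edge changes. This is even. We claim that
\begin{equation}\tag{$*$}
\text{if $\iota(E)\geq0$, then an edge inside $E$ joins two sources or two sinks.}
\end{equation}
Indeed, cutting along any other edge lowers the total $\iota$ by at most two, so one of the two pieces has $\iota\geq0$. If the claim failed, we would arrive at a face of $G(U)$ with $\iota\geq0$. It has no corner changes, so it would be coherent.

Note that $\iota(E)\geq0$ if no edge change goes from forward to backward, and also if none goes from backward to forward.

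\emph{Step 3: Derivatives.} Let $\tau$ be free on $U$, with $s\geq1$ sources, and write $C=C(\tau)$ and $A=A(\tau)$. A forward-to-backward change cannot occur across an edge with a source as a label. By $(*)$, every disk face of $G(C)$ contains one of the $(sn-\delta(A))/2$ edges joining two sinks. By Euler's formula, $G(C)$ has at least $2c-n+(sn+\delta(C))/2$ disk faces. Hence
\begin{equation}\label{eq:cut}
\delta(C)+\delta(A)\leq2(n-2c).
\end{equation}

Let $U_0\subset U$ be a set, possibly empty, all of whose neighbors in $G_Q$ lie in $U_0\cup C$. Fix a sign $\epsilon$. The \emph{derivative of $\tau$ relative to $U_0$} is the following type on $U_0\cup C$. An arc with a sink in its interior is oriented along $K$ if the sink has sign $\epsilon$, and against $K$ otherwise. The other arcs keep their orientations.

The derivative is free. Suppose that $E$ is a coherent face for it, and travel in the direction of its corners. The sinks of $\tau$ inside these corners have one character, so no edge joins two of them, and there are no sources inside them. An edge across which $\tau$ changes from forward to backward has no label in $C$, so it has both labels in $U_0$. But on a corner starting at a label in $U_0$, the type $\tau$ starts forward, whether or not the arc contains a sink. Thus $\iota(E)\geq0$, contradicting $(*)$.

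Starting from $\tau$, take derivatives relative to the empty set for as long as the sources or the sinks are not uniform. Before each step, reverse the current type if necessary so that its sinks are not uniform. The number of switches decreases and stays positive. We obtain free types $\tau_1=\pm\tau,\tau_2,\dots,\tau_k$, with $C(\tau_k)$ and $A(\tau_k)$ both uniform. By \eqref{eq:cut} we may arrange, reversing $\tau_k$ if necessary, that $\delta(C(\tau_k))\leq n-2c$.

\emph{Step 4: Let $\emptyset\neq U_0\subset U$ and $\emptyset\neq\Sigma\subset C(\tau_k)\setminus U_0$. If all neighbors of $U_0$ lie in $U_0\cup\Sigma$, then $U_0$ has a free type.} Put $\rho_1=\tau_1$, and let $\rho_{i+1}$ be the derivative of $\rho_i$ relative to $U_0$, using the same sign as for $\tau_{i+1}$. We claim that
$$C(\tau_i)\setminus U_0\subset C(\rho_i)\qquad\text{and}\qquad A(\rho_i)\setminus U_0\subset A(\tau_i).$$
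The first inclusion gives $\Sigma\subset C(\rho_i)$, so $\rho_{i+1}$ is defined.

For the inductive step, suppose that $\rho_{i+1}$ directs an arc $I$ toward its endpoint $x\in C(\rho_i)\setminus U_0$. The interior of $I$ contains a sink of $\rho_i$, which is a sink of $\tau_i$, and contains no source of $\tau_i$. So if $x\in C(\tau_i)$, then $\tau_{i+1}$ also directs $I$ toward $x$. This gives the first inclusion. If both arcs at $x$ are directed toward it, then $x$ must be the source of $\tau_i$ between their two sinks. This gives the second.

Write $\rho=\rho_k$ and $U'=U_0\cup A(\rho)$. Each arc of $K\setminus U'$ has a \emph{top}: its interior source if it has one, and otherwise the endpoint from which $\rho$ points away. Define $\rho'$ on $U'$ by orienting an arc along $K$ exactly when its top has the sign of $\Sigma$.

In a coherent face for $\rho'$, the tops of the arcs containing the corners have one character. So no edge inside it joins two sources of $\rho$. An edge across which $\rho$ changes from backward to forward has no sink as a label. Both its labels therefore lie in $U_0\cup\Sigma$ and are tops, which violates the parity rule. By $(*)$, the type $\rho'$ is free. Its switches outside $U_0$ lie in the uniform set $A(\tau_k)$, and it points along $K$ near $\Sigma$.

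Finally, orient an arc of $K\setminus U_0$ along $K$ if it has a switch of $\rho'$ in its interior, and as in $\rho'$ otherwise. Suppose that $E$ is a coherent face for this type, and travel in the direction of its corners. The switches of $\rho'$ inside its corners have one character, so no edge joins two of them. No corner is entirely backward for $\rho'$, since a corner is either a whole arc of $K\setminus U_0$ or has an end in $\Sigma$. Hence every maximal backward part of a corner has a corner change at one end at least. This gives $\iota(E)\geq0$, contradicting $(*)$.

\emph{Step 5: Conclusion.} Call $U$ a \emph{candidate} if it is the set of all vertices, or if it is the set of vertices in a complementary region of a connected uniform subgraph $\Theta\subset G_Q$ and contains a vertex of the sign opposite to $\Theta$. Choose a smallest candidate $U$ with a free type $\tau$.

If $\tau$ has switches, let $C=C(\tau_k)$. Otherwise let $C$ consist of the vertices of $U$ of the sign opposite to $\Theta$, or of either sign if $U$ is everything. In the latter case the edges leaving $C$ join vertices of equal sign in $G_P$. If there were more than $n-2c$ of them, they would cut off a disk face whose vertices have one sign, and this would contain a coherent face. So in both cases $C$ is uniform and $\delta(C)\leq n-2c$.

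Let $\Sigma$ be a component of the subgraph spanned by $C$. Discard the complementary region of $\Sigma$ that contains $\Theta$, or any one region if $U$ is everything. If a remaining region contained a vertex of the sign opposite to $\Sigma$, its vertices would form a smaller candidate. That candidate would have a free type, by Step 4 or, if $\tau$ has no switches, by restriction.

So $\Sigma$ and the remaining regions contain vertices of only one sign, and at most $n-2c$ edges leave them. If the graph they contain is disconnected, pass to an innermost component and its faces. A regular neighborhood is the required web.
\end{proof}

\section{The structure of a web}

In this section $P$ is a single minimal sphere and $F$ is a web with $v$ vertices and at most $n-2$ ghosts. The faces of its graph that miss $\partial F$ are \emph{inner}, and the rest of $F$ is the \emph{outer face}. We identify labels with vertices of $G_P$. Each corner runs along one of the $n$ arcs of $K^*\setminus P$, and we name it by that arc.

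A \emph{Scharlemann face} is an inner disk face whose corners all have the same name, and its edges are \emph{Scharlemann edges}. An \emph{$x$--cycle} is a cycle that leaves each of its vertices by the label $x$. Some label $x$ has no ghost, so $F$ contains an $x$--cycle, and hence a Scharlemann face \cite[Lemma 2.6.2]{CGLS}. The edges of a Scharlemann face cut $P$ into disks called \emph{segments}.

\begin{lemma}\label{lem:sch}
All Scharlemann faces lie in $M_L$, have $p$ sides, and have the same corner. A segment contains at most $(n-2)/2$ labels.
\end{lemma}

\begin{proof}
A neighborhood of $P$, the face and its arc of $K^*$ is a twice-punctured lens space (or three-sphere) whose order is the number of sides. Its new boundary sphere $S$ has $|S|=n-2$, so it is not admissible. Hence that lens space is $L$. Two different corners would give a summand $\Z_p\oplus\Z_p$ of $H_1(M)$. For the last claim, apply Lemma \ref{lem:exchange} to a segment and its complement in $S$.
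\end{proof}

Write the labels in cyclic order as $1,2,\dots,m,-m,\dots,-2,-1$, with the Scharlemann corner $c_0$ between $-1$ and $1$. For $0<k<m$, let $c_{\pm k}$ be the corner between $\pm k$ and $\pm(k+1)$. Let $c_m=c_{-m}$ be the remaining corner. The \emph{level} of a label is its absolute value. The labels $\pm1$ are \emph{special}, and the others are \emph{regular}. We write $(i,x)$ for the end with label $x$ at the vertex $i$. Reversing $K^*$ exchanges the roles of positive and negative labels.

Walk around each face so that the labels increase at every vertex, and record the current corner as a point on the circle of labels. We move this point by the following rules.
\begin{itemize}
\item Traversing a non-Scharlemann edge from label $x$ to label $y$ moves it backward over the labels in the open cyclic interval $(y,x)$. We say that these labels are \emph{passed}.
\item Traversing a Scharlemann edge either leaves it at $c_0$ or moves it forward from $c_{-1}$ to $c_1$.
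\item Stepping over a ghost moves it forward over the label of the ghost.
\end{itemize}
The two ends of an edge have different labels, by the parity rule. So the two traversals of a non-Scharlemann edge together pass each of the other $n-2$ labels once.

An inner disk face $f$ passes every regular label the same number $w(f)$ of times. If $w(f)=0$, then $f$ is either a Scharlemann face or \emph{two-cornered}. The latter means that its corners are $c_{\pm1}$, that it has a Scharlemann edge and an edge with labels $\{2,-2\}$, and that each of its non-Scharlemann edges has a label $\pm2$.

Form a graph whose nodes are the faces, joining two faces across each Scharlemann edge. Call its components \emph{clusters}. The next lemma adapts the cluster and ``seemly pair'' arguments of Hoffman \cite{Hoffman} and Lee, Oh and Teragaito \cite{LOT}.

\begin{lemma}\label{lem:cluster}
No cluster is a tree consisting of inner disk faces with $w=0$.
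\end{lemma}

\begin{proof}
Suppose that such a cluster has $s$ Scharlemann faces. Then $s\geq1$, and it has $(p-1)s+1$ two-cornered faces. The non-Scharlemann edges of these lie in the single region of $P$, complementary to the Scharlemann edges, that contains $\pm2$. Starting from this region, number the Scharlemann edges $e_1,\dots,e_{ps}$ around the label $1$.

The Scharlemann faces have parallel boundaries on the torus obtained by tubing $P$ along $c_0$. So for $1\leq t\leq s$, one of them has edges $e_t,e_{t+s},\dots,e_{t+(p-1)s}$. Let $D_t$ be the disk between $e_t$ and $e_{t+(p-1)s}$ that misses $\pm2$. It is the complement of a segment, so $|D_t|\geq(n-2)/2$.

Only $(p-1)s-1$ of the edges $e_i$ lie inside $D_t$, so at least two of the two-cornered faces avoid its interior. Call such a face \emph{left}, \emph{right} or \emph{mixed}, according as its edges $e_i$ all precede $D_t$, all follow it, or neither. For $t=1$ there is a right face, and for $t=s$ there is a left face. Only $(p-1)s$ edges lie inside $D_t$ or $D_{t+1}$, so some face avoids both, and it is of the same kind for both. It follows that for some $t$ there are two faces $f$ and $f'$ of different kinds.

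Their boundaries are disjoint nonseparating curves on the genus two surface obtained by tubing $P$ along $c_{\pm1}$. If the curves are not parallel, compressing along both gives a sphere $S$ containing $D_t$.

Suppose that they are parallel. Each curve crosses each tube in one direction only, so the annulus between them meets $P$ in rectangles that pair the edges of $f$ with those of $f'$. Since the kinds differ, one rectangle contains $D_t$. In this case let $S$ be the union of the annulus, $f$ and $f'$.

In both cases $|S|\leq n-4$, so Lemma \ref{lem:exchange} gives $|D_t|\leq(n-4)/2$. This is a contradiction.
\end{proof}

Parts (1) and (4) below are known consequences of Hoffman's work; see \cite{Zufelt}.

\begin{proposition}\label{prop:structure}
The web $F$ has the following properties.
\begin{enumerate}
\item Its graph is connected. Each regular label has exactly one ghost, and the special labels have none.
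\item Every inner face has $w\leq1$. The outer face passes no regular label and has a Scharlemann edge.
\item There is a Scharlemann face $\sigma$ such that $p-1$ of its edges adjoin inner faces whose corners read $c_1^ac_{-1}^b$, with $a,b\geq1$.
\item Every $x$--cycle bounds a Scharlemann face.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider any web inside $F$ whose graph is connected, with $V$ vertices, $E$ edges, $E_0$ Scharlemann edges and $\Phi$ faces. Fix a regular label $z$, and let $g_z$ be its number of ghosts. For a cluster $Z$, let $w_z(Z)$ be the number of times its faces pass $z$. Then
$$\sum_Zw_z(Z)=E-E_0-(V-g_z),\qquad\sum_Z(1-b_1(Z))=\Phi-E_0.$$
Since $V-E+\Phi=2$, we obtain
\begin{equation}\label{eq:index}
\sum_Z\big(w_z(Z)+b_1(Z)-1\big)=g_z-2.
\end{equation}
By Lemma \ref{lem:cluster}, every term is nonnegative except possibly that of the cluster $Z_\infty$ of the outer face. Hence
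\begin{equation}\label{eq:outer}
g_z-w_z(Z_\infty)\geq1+b_1(Z_\infty)\geq1.
\end{equation}

An innermost component of the graph of $F$ therefore has at least $n-2$ ghosts, and cannot be enclosed by another component. This proves (1).

Now $g_z=1$ for $F$. So $Z_\infty$ is a tree with $w_z=0$, and every other term of \eqref{eq:index} vanishes. The walk around the outer face winds once forward around the circle of labels, and it can only cross the special labels in that direction along a Scharlemann edge. This proves (2). For (3), take a Scharlemann face in $Z_\infty$ farthest from the outer face.

A neighborhood of the disk bounded by an $x$--cycle is a connected web with no ghost labeled $x$. By \eqref{eq:outer}, its outer walk winds forward at least once. So $x$ is special and the cycle contains a Scharlemann edge. Following the label $x$ from that edge traces out a Scharlemann face, which proves (4).
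\end{proof}

By (2), the ghosts occur in cyclic order around $\partial F$. For $|k|\geq2$, the part of the outer face between the ghosts on either side of $c_k$ has only corners named $c_k$. Let $O_k$ be the set of vertices at these corners.

Number the vertices of $F$ by $\Z_v$, in order along $K$. The following argument is due to Zufelt \cite{Zufelt}.

\begin{lemma}\label{lem:flux}
Suppose that two edges of $F$ with labels $\{x,y\}$ bound a disk in $P$ with no special label in its interior. Then equally many ends of edges of $F$ enter the disk at $x$ and at $y$. The vertices of any Scharlemann face are equally spaced in $\Z_v$.
\end{lemma}

\begin{proof}
Edges of $F$ join labels of opposite signs, and each regular label meets $v-1$ of them. So the two numbers are congruent modulo $v-1$. Both lie between $0$ and $v-2$.

Let $i_0,\dots,i_{p-1}$ be the vertices of a Scharlemann face, in order along $K$. Its edges join $(i_t,1)$ to $(i_{t+d},-1)$ for some $d$ coprime to $p$. Applying the first statement to the segments shows that the gaps following $i_t$ and $i_{t+d}$ are equal. Hence all the gaps are equal.
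\end{proof}

We keep the notation $d$ for this shift in the case of $\sigma$. The Heegaard diagram given by $\sigma$ shows that $L\cong\pm L(p,d)$.

An end $(i,x)$ \emph{descends} if it belongs to an edge whose other label has level at most $|x|$. It is \emph{mirrored} if that other label is $-x$. A \emph{band of length $\ell$} from $i$ to $j$ consists of edges joining $(i,k)$ to $(j,-k)$ for $1\leq k\leq\ell$, together with the bigons $c_kc_{-k}$ between them.

\begin{lemma}\label{lem:descend}
Suppose that $(i,k)$ descends, where $2\leq k<m$. Then the corner $c_k$ at $i$ lies in an inner face $f$, and $(i,k+1)$ descends. If $(i,k+1)$ is mirrored, then so is $(i,k)$, and $f$ reads $c_kc_{-k}^b$.
\end{lemma}

\begin{proof}
On entering $i$ by the label $k$, the face $f$ passes every label of level greater than $k$. By Proposition \ref{prop:structure}(2), it is inner and does not pass these labels again. So $(i,k+1)$ descends.

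If $(i,k+1)$ is mirrored, then on leaving $i$ the face passes every label of level at most $k$. It therefore did not pass $-k$ on entering, so $(i,k)$ is mirrored. The remaining sides pass no regular label, so the remaining corners are all $c_{-k}$.
\end{proof}

\begin{lemma}\label{lem:bigons}
Let $1\leq k<m$.
\begin{enumerate}
\item If there are inner faces $c_k^ac_{-k}$ and $c_kc_{-k}^b$ with $a,b\geq1$, then $a=b=1$.
\item The edges of two distinct bigons $c_kc_{-k}$ form two circles in $P$. The disjoint disks $\Delta$ and $\Delta'$ bounded by these circles contain the same number of labels, and this number is less than $(n-2)/2$. The two disks lie on the same side of the annulus formed by the bigons.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, a neighborhood $W$ of $P$, the two faces and the arcs $c_{\pm k}$ has cyclic fundamental group of order $ab-1$. Its new boundary is a sphere $S$ with $|S|=n-4$. By geometrization $\pi_1(Y)$ is not cyclic, so $Y$ is not a summand of $W$. If the faces lie in $M_L$, then adding $c_0$ and $\sigma$ to $W$ gives a summand $\Z_{ab-1}\oplus\Z_p$ of $H_1(M)$, so $L$ is not a summand of $W$ either. Thus $S$ is admissible, which is a contradiction.

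(2) Extend the bigons to $K^*$ to form the annulus. It separates its side of $P$, so $\Delta$ and $\Delta'$ lie on the same side of it. Pushing it to that side makes it disjoint from $K^*$. Since $|\Delta|+|\Delta'|\leq n-4$, two applications of Lemma \ref{lem:exchange} give $|\Delta|=|\Delta'|$.
\end{proof}

We can now produce the blocks promised in the introduction.

\begin{proposition}\label{prop:block}
Suppose that $p\geq4$, and that $F\subset Q$ contains every edge of $G_Q$ joining two of its vertices. Then there is a set $R^+$ of $v-3v/p+1$ consecutive vertices such that each $i\in R^+$ has a band of length two to $i+dv/p$. The level one edges of these bands are parallel in $P$, in their given order.
\end{proposition}

\begin{proof}
Call the $p-1$ edges in Proposition \ref{prop:structure}(3) \emph{good}. If a good edge joins $(i,1)$ to $(j,-1)$, then $(i,2)$ and $(j,-2)$ descend. By Lemma \ref{lem:descend}, so do $(i,k)$ and $(j,-k)$ for all $k\geq2$.

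Let $D$ be a segment of $\sigma$ that contains a label, and choose one of least level $\ell$ in it. By symmetry we may assume that this label is $+\ell$. For each good edge, the edge at $(i,\ell)$ stays in $D$. So it is mirrored or ends at a special label, which is determined by the parity rule.

Suppose that two of these edges end at the special label. They bound a disk in $D$. By equal spacing, and allowing for the ghost, at least $v/p-2$ ends enter this disk at $\ell$. At most $v/p-3$ enter it at the special label, since only $v/p-1$ enter $D$ there. This contradicts Lemma \ref{lem:flux}.

So $(i,\ell)$ is mirrored for at least $p-2$ good edges. In particular $-\ell\in D$, and the same conclusion holds for the ends $(j,-\ell)$. By Lemma \ref{lem:descend} and the form of the faces adjoining good edges, for $1\leq k<\ell$ the faces at the former vertices read $c_kc_{-k}^b$ and those at the latter read $c_k^ac_{-k}$. They are all bigons, by Lemma \ref{lem:bigons}(1). Thus $p-2$ edges of $\sigma$ begin bands of length $\ell$. Choose $D$ so that $\ell$ is as large as possible.

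Any two of these bands give disjoint circles $\gamma_1,\dots,\gamma_\ell$ in $P$, where $\gamma_k$ runs through the labels $\pm k$. By Lemma \ref{lem:bigons}(2), each $\gamma_k$ has a side $\Delta_k$ with fewer labels than the other, and $|\Delta_k|$ is independent of $k$. The disk $\Delta_1$ is a union of segments. If it contained a label, it would contain one of some level $k\leq\ell$. Then $\gamma_k$ would bound a disk inside $\Delta_1$ with fewer than $|\Delta_1|$ labels, which is impossible. So every $\Delta_k$ is empty.

Consequently, all regular labels lie in one of the regions into which our $p-2$ edges cut $P$. Take the two bands whose edges bound that region. Their disk $\Delta_1$ consists of at least $p-3$ segments. As $G_P$ has no monogons, the edges in $\Delta_1$ are parallel, and so are those in $\Delta_2$. By the last sentence of Lemma \ref{lem:bigons}(2), the two families join the same pairs of vertices of $G_Q$. They give the required bands at all the vertices of $F$ spanned by $p-3$ adjacent segments.
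\end{proof}

Put $R^-=R^++dv/p$. Next we show that no band can run all the way around. The use of a circle linking the band is modeled on Thompson's proof of Property P for band sums \cite{Thompson}.

\begin{lemma}\label{lem:full}
There is no band of length $m$.
\end{lemma}

\begin{proof}
Such a band, extended to $K^*$, exhibits $K^*$ as a band sum of two knots $K_0$ and $K_1$, formed from the arcs $c_0$ and $c_m$. Regard each corner as an element of $\pi_1(M_L)$ or $\pi_1(M_Y)$. Then $K^*$ represents $c_0gc_mg^{-1}$, where $g=c_1\cdots c_{m-1}$. This element normally generates $\pi_1(M_L)*\pi_1(M_Y)$. Hence $c_m$ lies in $M_Y$, and neither $K_0$ nor $K_1$ is null-homotopic. After a small push, $P$ separates $K_0$ from $K_1$.

Let $E\subset M$ be a small disk crossing the band in a cocore, so that $|E|=2$, and let $u=\partial E\subset X$. Perform surgery on $u$ with the framing given by $E$, and cut along the sphere obtained by capping off $E$. The result is $M$ with two balls removed. Slide these balls along the two halves of the band. This shows that the surgered pair is obtained from $(M,K_0\cup K_1)$ by removing a small ball centered on each $K_i$ and identifying the two boundary spheres.

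In this description, $P$ becomes a nonseparating sphere disjoint from $K^*$. So a surgery on $u\subset X$ contains a nonseparating sphere, and hence so does a surgery on $u\subset S^3$. By Gabai \cite{Gabai}, $u$ is unknotted in $S^3$.

Let $V$ be the solid torus complementary to $u$. Surgery of slope $r$ on $K\subset V$ gives the exterior of $u$ in $M$, which is reducible because $u$ bounds $E$. Scharlemann \cite{Sch} proved that a reducible surgery on a knot in a solid torus is cabled, unless the knot lies in a ball. So $K$ lies in a ball in $V$, and $u$ bounds a disk in $X$.

Make this disk meet the interior of $E$ minimally. An innermost subdisk, together with a subdisk of $E$, forms a sphere that meets $K^*$. Spheres in $M$ separate, so it meets $K^*$ in both points of $E\cap K^*$. Its two sides contain loops homotopic to $K_0$ and $K_1$. It is therefore a reducing sphere meeting $K^*$ twice, which is a contradiction.
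\end{proof}

\begin{corollary}\label{cor:miss}
In the setting of Proposition \ref{prop:block}, each set $O_k$ is disjoint from $R^+$ or from $R^-$.
\end{corollary}

\begin{proof}
For $2\leq|k|<m$ this follows from Lemma \ref{lem:descend}. Suppose that $i\in O_m\cap R^+$ and $j\in O_m\cap R^-$. The ends $(i,m)$ and $(j,-m)$ descend, and they are mirrored because the outer face passes no regular label. By Lemmas \ref{lem:descend} and \ref{lem:bigons}(1), the band at $i$ extends to length $m$. This contradicts Lemma \ref{lem:full}.
\end{proof}

\section{Proof of Theorem \ref{thm:two}}

We will apply the previous section to two spheres at once, so we first separate them.

\begin{lemma}\label{lem:disjoint}
Minimal spheres $P_1$ and $P_2$ for two lens space summands can be chosen to be disjoint.
\end{lemma}

\begin{proof}
Choose them to meet in as few circles as possible, all in $X$. If they meet, then among all disks that these circles bound in either sphere, take an innermost one $D'$ with $|D'|$ least. Say $D'\subset P_2$. By Lemma \ref{lem:exchange}, replacing one of the two disks in $P_1$ bounded by $\partial D'$ with $D'$ gives an admissible sphere. It is again minimal, and it meets $P_2$ in fewer circles.
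\end{proof}

\begin{repA}
Let $K$ be any knot in $S^3$. If $|r|\notin\{6,10,12\}$, then $S^3_r(K)$ has at most two prime summands.
\end{repA}

\begin{proof}
Suppose that $M=S^3_r(K)$ has more than two summands. Then the surgery is not cabled, and $M\cong L_1\#L_2\#Y$, where $L_1$ and $L_2$ have coprime orders $p<q$ and $|r|=pq$. If $q=3$, then $|r|=6$, so assume that $q\geq4$.

Choose disjoint minimal spheres $P_i$ for $L_i$, and put $n_i=|P_i|$. Proposition \ref{prop:web} gives a web $F$ with at most $n_1+n_2-4$ ghosts. It is a web for each $P_i$ separately, so by Proposition \ref{prop:structure}(1) it has exactly $n_i-2$ ghosts for $P_i$. The symbols $c_k$, $O_k$ and $R^\pm$ will refer to $P_2$.

Suppose that the Scharlemann corner of one sphere contains a label $x$ of the other. At the vertices of a Scharlemann face of the first sphere, the edges labeled $x$ stay inside that face. So they contain an $x$--cycle, which bounds a Scharlemann face of the second sphere by Proposition \ref{prop:structure}(4). Both faces have equally spaced vertices, so one of $p$ and $q$ divides the other. This is false. Hence the Scharlemann corner of $P_1$ lies inside a corner $c_k$ of $P_2$, and $k\neq0$.

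We claim that the vertices of some Scharlemann face of $P_1$ avoid $R^+$ or avoid $R^-$. If $k=\pm1$, any such face lies in a face for $P_2$ with at least $p\geq2$ corners named $c_k$. That face is not a bigon $c_1c_{-1}$, so the vertices avoid $R^\pm$.

If $|k|\geq2$, let $x$ be a special label of $P_1$. The arcs labeled $x$ at the vertices of $O_k$ are not ghosts, and they are disjoint from $P_2$, so they end at vertices of $O_k$. Thus $O_k$ contains the vertices of an $x$--cycle. The claim now follows from Proposition \ref{prop:structure}(4) and Corollary \ref{cor:miss}.

The complement of $R^\pm$ consists of $3v/q-1$ consecutive vertices. Since it contains $p$ equally spaced vertices, we have
$$\frac{p-1}{p}<\frac3q.$$
The only coprime solutions with $2\leq p<q$ and $q\geq4$ are $(2,5)$ and $(3,4)$. Hence $|r|$ is $10$ or $12$.
\end{proof}

\section{Proof of Theorem \ref{thm:cable}}

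We return to a single minimal sphere for $L$. Assume that $p\geq4$, and let $F$ be the web given by Proposition \ref{prop:web}. We first make the bands of the block equally long. The resulting web need not lie in $Q$.

\begin{lemma}\label{lem:normal}
After an isotopy of $F$ that preserves $\sigma$, the vertices and the number of ghosts, there is an $\ell$ with $2\leq\ell<m$ such that every band starting in $R^+$ extends to length $\ell$ and none extends further.
\end{lemma}

\begin{proof}
Suppose that all of the bands have length $\ell$, and that some but not all extend. Take consecutive $i,j\in R^+$ such that the face at the corner $c_\ell$ is a bigon for $i$ but not for $j$. By Lemma \ref{lem:bigons}(2), their level $\ell$ edges bound a rectangle in $P$ containing no label.

The bigon, this rectangle, and the two strips of $\partial X$ between the corresponding corners together form a disk. Push it slightly so that its boundary consists of an arc in $P$ and an arc in the face at $j$, the latter cutting off the corners $c_{-\ell}$ and $c_\ell$. Its interior misses $F\cup P$.

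Isotoping $F$ across this disk reconnects two distinct edges and lengthens the band at $j$. It affects neither $\sigma$ nor the other bands of the block, and the result is again a web. We repeat this process, which stops before length $m$ by Lemma \ref{lem:full}.
\end{proof}

\begin{repB}
Suppose that a reducible surgery on a nontrivial knot in $S^3$ is not cabled. Then each of its lens space summands is, up to orientation, $L(p,1)$ or $L(p,2)$ with $p\leq29$.
\end{repB}

\begin{proof}
There is nothing to prove if $p\leq3$. By Lemma \ref{lem:descend}, the vertex with the ghost $m$ is not in $R^+$, and the vertex with the ghost $-m$ is not in $R^-$. Both lie in $O_m$, so by Corollary \ref{cor:miss} one of them lies in neither set. The complement of $R^+$ is an interval of $3v/p-1$ vertices, and we have shown that it meets its translate by $dv/p$. Therefore $d\equiv\pm1$ or $\pm2\pmod p$.

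To bound $p$ we count subwords, in the manner of Brooks \cite{Brooks}. Arrange $F$ as in Lemma \ref{lem:normal}. The set $R^+$ contains at most $p-2$ of any $p$ equally spaced vertices. So its bands join the vertices into chains without forming a cycle, and there are
$$N=v-|R^+|=3v/p-1$$
chains, counting single vertices. Collapse each chain, with its bands, to a vertex, and collapse $\partial F$ to a vertex $\infty$. This gives a connected graph $\Gamma$ on a sphere with $N+1$ vertices.

Every face of $\Gamma$ has at least two sides. The faces at $\infty$ each have two ghosts. An inner face can lose level one edges between corners $c_0$ and, since $w\leq1$, at most one level $\ell$ edge between $c_{-\ell}$ and $c_\ell$. If it loses both kinds, two sides survive between them. If it loses only a level $\ell$ edge, it had at least three sides, by Lemma \ref{lem:normal}. If it loses only level one edges and fewer than two sides survive, it was a Scharlemann face; but such a face loses at most $p-2$ edges.

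By Euler's formula, the faces of $\Gamma$ that are not bigons therefore have at most
\begin{equation}\label{eq:corners}
3\big(2(N+1)-4\big)=6N-6
\end{equation}
corners in total.

Regard each corner as a letter in the alphabet $\pi_1(M_L)\sqcup\pi_1(M_Y)$, multiplying corners that have been merged. The bands give $c_{-k}=c_k^{-1}$ for $0<k<\ell$. Define the words $g=c_1\cdots c_{\ell-1}$ and $T=c_{\ell+1}\cdots c_m\cdots c_{-\ell-1}$, and let $J$ be the single letter $c_{-\ell}c_\ell$. Words will never be reduced. A chain of $t$ vertices carries the cyclic word
$$(c_0^t)\;g\;c_\ell\;T(JT)^{t-1}\;c_{-\ell}\;g^{-1},$$
in which $c_0^t$ is one letter.

At $\infty$, give the corner facing $c_k$ the letter $c_k^{-1}$ for $|k|\geq2$, and give the last corner any letter. That corner is not in a bigon, by Proposition \ref{prop:structure}(2). Thus the two letters of every bigon of $\Gamma$ are mutually inverse.

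Write $TJ$, up to cyclic permutation, as $\rho^e$, where $\rho$ is not a proper power and is lexicographically least among its cyclic permutations for some ordering of the letters. Then no proper prefix of $\rho$ is a suffix. So distinct occurrences of $\rho$ in a cyclic word are disjoint, and likewise for $\rho^{-1}$.

We claim that $\rho^{-1}$ does not occur in a power of $TJ$. Otherwise the letters $x_i$ of the periodic word would satisfy $x_{a-i}=x_i^{-1}$ for some $a$. The letters alternate between the two groups, so $a$ is even. Then $TJ$ is conjugate to an element $xhyh^{-1}$ with $x^2=y^2=1$.

Now $K^*$ represents the product of $c_0$ and a conjugate of $TJ$. Projecting to $\pi_1(Y)$, we find that this group is normally generated by involutions. Since $Y$ is prime, it is spherical, and its fundamental group has a unique involution. Thus $Y\cong\mathbb{RP}^3$, a lens space. This contradiction proves the claim.

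At each vertex of $\Gamma$, count the occurrences of $\rho$ minus those of $\rho^{-1}$, and let $\Psi$ be the total. For a chain of $t$ vertices, the subword $T(JT)^{t-1}$ contributes $te-1$, and the contributions of $g$ and $g^{-1}$ cancel. Each of the three remaining letters lies in at most one occurrence of $\rho^{-1}$. So the chain contributes at least $te-4$. In the same way, $\infty$ contributes at least $-(e-1)-3$. Hence
$$\Psi\geq ev-4N-e-2\geq v-4N-3.$$

On the other hand, an occurrence all of whose corners lie in bigons cancels against the inverse occurrence across those bigons. The other occurrences of $\rho$ contain distinct corners counted by \eqref{eq:corners}, so $\Psi\leq6N-6$. Therefore
$$v\leq10N-3<30v/p,$$
and $p\leq29$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} H. Bodish and R. DeYeso III, \emph{Obstructing reducible surgeries: slice genus and thickness bounds}, arXiv:2209.01672.

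\bibitem{Brooks} R. Brooks, \emph{Some remarks on bounded cohomology}, Riemann surfaces and related topics, Ann. of Math. Stud. 97 (1981), 53--63.

\bibitem{CGLS} M. Culler, C. McA. Gordon, J. Luecke and P. B. Shalen, \emph{Dehn surgery on knots}, Ann. of Math. 125 (1987), 237--300.

\bibitem{Gabai} D. Gabai, \emph{Foliations and the topology of 3-manifolds. III}, J. Differential Geom. 26 (1987), 479--536.

\bibitem{GAS} F. Gonz\'alez-Acu\~na and H. Short, \emph{Knot surgery and primeness}, Math. Proc. Cambridge Philos. Soc. 99 (1986), 89--102.

\bibitem{Gordon} C. McA. Gordon, \emph{Combinatorial methods in Dehn surgery}, arXiv:math/9704223.

\bibitem{GL87} C. McA. Gordon and J. Luecke, \emph{Only integral Dehn surgeries can yield reducible manifolds}, Math. Proc. Cambridge Philos. Soc. 102 (1987), 97--101.

\bibitem{GL89} C. McA. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

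\bibitem{Greene} J. E. Greene, \emph{L-space surgeries, genus bounds, and the cabling conjecture}, J. Differential Geom. 100 (2015), 491--506.

\bibitem{Grove} C. Grove, \emph{Cabling conjecture for small bridge number}, arXiv:1507.01317.

\bibitem{Hoffman} J. A. Hoffman, \emph{There are no strict great $x$-cycles after a reducing or $P^2$ surgery on a knot}, J. Knot Theory Ramifications 7 (1998), 549--569.

\bibitem{Howie02} J. Howie, \emph{A proof of the Scott--Wiegold conjecture on free products of cyclic groups}, J. Pure Appl. Algebra 173 (2002), 167--176.

\bibitem{Howie10} J. Howie, \emph{Can Dehn surgery yield three connected summands?}, Groups Geom. Dyn. 4 (2010), 785--797.

\bibitem{LOT} S. Lee, S. Oh and M. Teragaito, \emph{Reducing Dehn fillings and small surfaces}, Proc. London Math. Soc. 92 (2006), 203--223.

\bibitem{Meier} J. Meier, \emph{A note on cabled slice knots and reducible surgeries}, arXiv:1507.04562.

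\bibitem{Moser} L. Moser, \emph{Elementary surgery along a torus knot}, Pacific J. Math. 38 (1971), 737--745.

\bibitem{Parry} W. Parry, \emph{All types implies torsion}, Proc. Amer. Math. Soc. 110 (1990), 871--875.

\bibitem{Sch} M. Scharlemann, \emph{Producing reducible 3-manifolds by surgery on a knot}, Topology 29 (1990), 481--500.

\bibitem{Thompson} A. Thompson, \emph{Property P for the band-connect sum of two knots}, Topology 26 (1987), 205--207.

\bibitem{VS} L. G. Valdez S\'anchez, \emph{Dehn fillings of 3-manifolds and non-persistent tori}, Topology Appl. 98 (1999), 355--370.

\bibitem{Zufelt} N. Zufelt, \emph{Divisibility of great webs and reducible Dehn surgery}, arXiv:1410.3442.

\end{thebibliography}

\end{document}
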